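\documentclass[12pt,oneside,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Reorderable rings and the exchange property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{endomorphism ring, exchange property, finite topology, infinite summation, reorderable ring}
\subjclass[2020]{Primary 16D70, 16S50, Secondary 08A65, 16W80}

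\begin{abstract}
Nielsen's reorderable rings axiomatize infinite summation in endomorphism rings. The axiomatization is shown to be complete, in the sense that the reorderable rings are exactly the quotients of endomorphism rings by ideals closed under sums.

Rings of series like those in the proof are then used to answer, in the negative, the question of Crawley and J\'onsson whether the finite exchange property implies the full exchange property. There is a countably generated module with finite exchange but without countable exchange. Moreover, for every infinite cardinal $\kappa$ there is a module with the $\mu$-exchange property for all $\mu<\kappa$, but not for $\mu=\kappa$.
\end{abstract}

\maketitle

\section{Introduction}

A family of endomorphisms of a module can be summed whenever each element of the module is killed by all but finitely many of its members. Nielsen \cite{Nielsen}, building on unpublished work of Corner, singled out one law obeyed by these sums, called left reorderability. His main theorem \cite[Theorem 10.5]{Nielsen} says that this law and three minor conditions imply all the other axioms on his list. He calls the resulting structures \emph{reorderable rings}, and asks whether endomorphism rings obey further laws, especially laws inherited by quotients.

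We prove that no further law of the latter kind exists. Every reorderable ring, together with its summation, is a quotient of an endomorphism ring (Theorem \ref{Thm:Representation}). As a consequence, an ideal closed under sums need not be closed in the finite topology (Corollary \ref{Cor:Dense}), which answers \cite[Question 11.9]{Nielsen}.

The last section of \cite{Nielsen} points toward an older problem. For a cardinal $\mu$, a module $M$ has the \emph{$\mu$-exchange property} if, whenever $M$ is a direct summand of $\bigoplus_{i\in I}A_i$ with $|I|\leq\mu$, it has a complement of the form $\bigoplus_{i\in I}A_i'$ with $A_i'\subseteq A_i$. It has \emph{finite}, \emph{countable}, or \emph{full} exchange if this holds for all finite $\mu$, for $\mu=\aleph_0$, or for all $\mu$. Crawley and J\'onsson \cite{CJ} asked in 1964 whether finite exchange implies full exchange. The answer is positive for direct sums of indecomposables \cite{ZZ}, for quasi-continuous modules \cite{OR}, and for modules with abelian endomorphism rings \cite{NielsenAbelian}. Cohopfian modules with finite exchange have countable exchange \cite{NielsenCountable}. The general question is recorded as open in \cite[Section 11]{Nielsen}.

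We show that the answer is negative at every infinite cardinal. Theorem \ref{Thm:Countable} gives a countably generated module with finite exchange but not countable exchange. Theorem \ref{Thm:Hierarchy} gives, for each infinite cardinal $\kappa$, a module with $\mu$-exchange exactly when $\mu<\kappa$. In particular, countable exchange does not imply full exchange. The modules are over algebras over any prescribed field, and the proofs are in ZFC.

In both constructions we start with a summable family of indeterminates and freely adjoin solutions to all smaller exchange problems. A normal form then shows that the ring is complete, and that the original family has no orthogonal refinement. The use of normal forms follows the ideas surrounding the diamond lemma \cite{Bergman}. Characterizations of exchange elements by equations appear in \cite{Nicholson} and \cite{KLN}. Section \ref{Section:Countable} is independent of Sections \ref{Section:Cells} and \ref{Section:Hierarchy}, and is the quickest route to a counterexample.

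\section{Complete rings and series}

Rings are unital, and endomorphisms of right modules are written on the left. A \emph{complete ring} is a complete Hausdorff topological ring in which left ideals form a base of neighborhoods of $0$. A family in such a ring is \emph{null} if every open left ideal contains all but finitely many of its members. Null families have sums, as limits of finite subsums. A left module is \emph{discrete} if the annihilator of each element is open.

The following realization is known; see \cite{PS}. We include the proof because we need the number of generators.

\begin{lemma}\label{Lemma:Realize}
Let $E$ be a complete ring with a base $\mathscr U$ of open left ideals. Put $M:=\bigoplus_{U\in\mathscr U}E/U$, and let $R:=\End({}_EM)$ act on the right. Then $M_R$ is generated by the cosets $1+U$, and $E=\End(M_R)$. The finite topology is the given topology, so the summable families are the null families, with the same sums.
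\end{lemma}
\begin{proof}
Each $m\in M$ is killed by some $U\in\mathscr U$, and hence lies in $(1+U)R$. An endomorphism of $M_R$ commutes with the projections onto the summands and with the maps $E/U\to E/U'$ for $U\subseteq U'$. Its values on the generators therefore define an element of $\varprojlim E/U=E$, with which it agrees. The annihilators of the generators are the members of $\mathscr U$.
\end{proof}

Fix a commutative ring $k$ and an alphabet that is partitioned into \emph{blocks}. The empty word is $\eps$. For a formal series $f=\sum_wf(w)w$ over $k$, a set $T$ of words, and a word $u$, put
\[
f|_T:=\sum_{w\in T}f(w)w,\qquad f/u:=\sum_wf(wu)w,\qquad T/u:=\{w\,:\,wu\in T\}.
\]

\begin{definition}\label{Def:F}
A \emph{tree} is a nonempty set $T$ of words, closed under taking suffixes, such that for each $u\in T$ every block contains only finitely many letters $y$ with $yu\in T$. Let $F$ be the set of series $f$ such that $f|_T$ has finite support for every tree $T$. The sets $U_T:=\{f\in F\,:\,f|_T=0\}$ are its basic neighborhoods of $0$.
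\end{definition}

Finite unions of trees are trees, as is $T/u$ when $u\in T$. The formula
\[
(fg)|_T=\sum_{u\in T}g(u)\,(f|_{T/u})\,u
\]
shows that $F$ is a ring under concatenation, that $U_T$ is a left ideal, and that right multiplications are continuous. Since $F=\varprojlim F/U_T$, it is a complete ring. Each block is a null family, and each map $f\mapsto f/u$ is continuous.

A discrete $F$-module is the same thing as a $k$-module with an operator for each letter, such that every element is killed by all but finitely many letters of each block. Indeed, for $m\neq0$ the words $w$ with $wm\neq0$ then form a tree, so $fm=\sum_wf(w)wm$ is a finite sum.

\begin{lemma}\label{Lemma:WellFounded}
Let $W$ be the union of the supports of a null family in $F$. The last letters of the words in $W$ lie in finitely many blocks. There is no infinite sequence of letters $y_1,y_2,\ldots$ such that each $y_n\cdots y_1$ is a suffix of a word in $W$.
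\end{lemma}
\begin{proof}
The set $W$ meets every tree in a finite set. If either claim fails, choose words $w_n\in W$ whose last letters lie in distinct blocks, or which end in $y_n\cdots y_1$, respectively. The suffixes of the $w_n$ form a tree containing infinitely many words of $W$.
\end{proof}

Thus we may use \emph{structural induction}: in treating a nonzero null family $(f_j)_j$, we may assume that $(f_j/y)_j$ has been treated for every letter $y$. The same applies to a single series $f=f(\eps)+\sum_y(f/y)y$. For example, if all blocks have size at most an infinite cardinal $\kappa$, then so do all supports. The lemma also shows that the support of a nonzero series contains a word that is not a proper suffix of another word in that support.

\section{Completeness of the reorderability axioms}

A \emph{summation system} $\Sigma$ on a set $X$ assigns sums in $X$ to certain families, called \emph{summable}. Suppose that $X$ is a multiplicative monoid. \emph{Left reorderability} says that if $(a_i)_{i\in I}$ is summable, if $(r_l)_{l\in L}$ is arbitrary, and if $H\subseteq I\times L$ is such that the inner sums on the left below exist, then
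\[
\sum_{i}\Bigl(\sum_{l:(i,l)\in H}r_l\Bigr)a_i=\sum_{l}r_l\Bigl(\sum_{i:(i,l)\in H}a_i\Bigr),
\]
with all sums existing. A \emph{reorderable ring} is such an $X$ in which, moreover, $\Sigma$ is surjective, singleton families with member $1$ sum to $1$, and $\Sigma(1,-1)=\Sigma()$ for some element $-1$. By \cite[Theorems 4.2 and 10.5]{Nielsen}, $X$ is then a ring with the following properties.
\begin{itemize}
\item[(R1)] Finite families have their usual sums. Reindexing, and inserting or deleting zeros, affects neither summability nor sums.
\item[(R2)] A summable family may be regrouped along any partition. A disjoint union of finitely many summable families is summable.
\item[(R3)] If $(a_i)_i$ is summable, and $(r_{j,i})_j$ is summable for each $i$, then $(r_{j,i}a_i)_{j,i}$ is summable with sum $\sum_i(\sum_jr_{j,i})a_i$. Also, $r\sum_ia_i=\sum_ira_i$.
\item[(R4)] No nonzero element occurs infinitely often in a summable family.
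\end{itemize}

An ideal $S$ is \emph{$\Sigma$-closed} if it contains the sum of every summable family of its elements. In the \emph{quotient summation} on $X/S$, the summable families and their sums are the images of those in $X$. Endomorphism rings are reorderable, and so are quotients of reorderable rings by $\Sigma$-closed ideals \cite[Theorem 11.6]{Nielsen}. These facts give one direction of the next theorem.

\begin{thm}\label{Thm:Representation}
A ring with a summation system is reorderable if and only if it is isomorphic, together with its summation, to the quotient of an endomorphism ring by a $\Sigma$-closed ideal.
\end{thm}
\begin{proof}
Let $X$ be reorderable, and put $\mu:=\max(|X|,\aleph_0)$. For each summable family $a\in X^{\mu}$ take a block of letters $y_{a,i}$, $i<\mu$, and put $\overline{y_{a,i}}:=a_i$. Form $F$ over $\Z$. It is an endomorphism ring by Lemma \ref{Lemma:Realize}. Define $p\colon F\to X$ by structural recursion, with $p(0):=0$ and
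\[
p(f):=f(\eps)+\sum_yp(f/y)\overline y.
\]
Only finitely many blocks contribute, so the sum exists by (R1)--(R3).

We claim that if $(f_j)_j$ is null with sum $f$, then $(p(f_j))_j$ is summable with sum $p(f)$. By structural induction, $\sum_jp(f_j/y)=p(f/y)$ for every letter $y$. Apply (R3) to each of the finitely many relevant blocks. It follows that the terms $p(f_j/y)\overline y$, together with the finitely many nonzero terms $f_j(\eps)$, form a summable family with sum $p(f)$. Regrouping by $j$ proves the claim. In particular, $p$ is additive.

We have $p(hy)=p(h)\overline y$ by definition. Applying the claim to $fg=g(\eps)f+\sum_yf(g/y)y$, and using structural induction on $g$, we obtain
\[
p(fg)=g(\eps)p(f)+\sum_yp(f)p(g/y)\overline y=p(f)p(g).
\]
So $p$ is a ring homomorphism with $\Sigma$-closed kernel. By (R4), a summable family in $X$ has at most $\mu$ nonzero members. It is therefore the image of a null family consisting of zeros and distinct letters from one block. Thus $p$ is onto, and the quotient summation is the given one.
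\end{proof}

\begin{cor}\label{Cor:Dense}
Some endomorphism ring has a proper $\Sigma$-closed ideal that is dense in the finite topology.
\end{cor}
\begin{proof}
Let $k$ be a field, and consider the ring of all functions $\{0,1\}^{\N}\to k$. Sum only those pointwise finite families having countably many nonzero members. This is a reorderable ring, and the functions of countable support form a proper $\Sigma$-closed ideal. Let $X$ be the quotient, and write $X=E/S$ as in Theorem \ref{Thm:Representation}.

If $S$ is not dense, it lies in a proper open left ideal $U$. Then $E/U$ is an $X$-module, and $m:=1+U$ is killed by all but finitely many members of each summable family in $X$. By repeated bisection, choose sets $C_0\supseteq C_1\supseteq\cdots$ meeting in one point, whose characteristic functions do not kill $m$. These functions form a summable family in $X$, since that point may be deleted. This is a contradiction.
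\end{proof}

\section{Finite exchange without countable exchange}\label{Section:Countable}

From now on $k$ is a field. By \cite[Proposition 3]{ZZ}, a module with endomorphism ring $E$ has $\mu$-exchange if and only if the following holds.
\begin{equation}\label{Eq:Criterion}
\parbox{0.83\textwidth}{For every summable family $(a_i)_{i\in I}$ in $E$ with $|I|\leq\mu$ and sum $1$, there are orthogonal idempotents $e_i\in Ea_i$ with sum $1$.}
\end{equation}
The case $\mu=2$ implies finite exchange \cite{CJ,Warfield}.

For elements $a,z$ of a ring, put $c:=a^2-a$ and $Q:=zcz+az+za-z+1$. Direct expansion gives
\begin{equation}\label{Eq:Riccati}
(a+zc)^2-(a+zc)=Qc,\qquad Qcz=zcQ+aQ-Qa.
\end{equation}
If $Q=0$, then $e:=a+zc$ is idempotent, with $e=(1+z(a-1))a$ and $1-e=(1+za)(1-a)$. This gives \eqref{Eq:Criterion} for the pair $(a,1-a)$. The second identity in \eqref{Eq:Riccati} will allow us to adjoin such an element $z$ freely.

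Put $\lambda:=|k|^{\aleph_0}$, which has uncountable cofinality. Take letters $x_n$ for $n\in\N$ and $z_\xi$ for $\xi<\lambda$. List the countably supported series in these letters as $(a_\xi)_{\xi<\lambda}$, with each occurring cofinally often. We will recursively declare certain ordinals $\xi$ \emph{active}, and choose for each a series $c_\xi$ and a word $w_\xi$. A \emph{$\xi$-word} is a word in the $x_n$ and the $z_\eta$ with $\eta<\xi$ active. The word $w_\xi$ will be a $\xi$-word.

A word is \emph{normal} if it has no factor $z_\eta w_\eta z_\eta$. Note that
\begin{equation}\label{Eq:Glue}
\parbox{0.83\textwidth}{if $uz_\eta$ and $z_\eta u'$ are normal, and one of $u,u'$ contains no $z_\theta$ with $\theta>\eta$, then $uz_\eta u'$ is normal.}
\end{equation}
Define \emph{heights} by $\hgt x_n:=n$ and $\hgt z_\xi:=\hgt w_\xi$. The height of a word is the largest height of its letters, and the height of a finite linear combination is the largest height of its words. Empty maxima are $0$.

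For $d\in\N$, let $B_d^\xi$ be the set of normal $\xi$-words in which every suffix $x_nu$ satisfies
\[
n\leq\max(d,\hgt u)+1.
\]
We drop the superscript when it is clear. Let $M_d^\xi$ be the vector space with basis $B_d^\xi$. Let $E_\xi$ be the space of series $f$ in normal $\xi$-words such that $f|_d:=f|_{B_d}$ has finite support for every $d$. These series have countable support.

Suppose the letters of the $\xi$-words act on a vector space. A vector has \emph{type} $d$ if it is killed by every normal $\xi$-word outside $B_d$. If each vector has a type, then every $f\in E_\xi$ acts by the finite sum $fv:=\sum_wf(w)wv$. We call the space a \emph{$\xi$-model} if, in addition,
\[
z_\eta c_\eta z_\eta+a_\eta z_\eta+z_\eta a_\eta-z_\eta+1
\]
acts as zero for each active $\eta<\xi$.

\begin{prop}\label{Prop:WordModels}
For each $\xi\leq\lambda$, the spaces $M_d^\xi$ are $\xi$-models, extending the structures at earlier stages, with the following properties.
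\begin{itemize}
\item[\textup{(a)}] If $u\in B_d$, and $y$ is a letter with $yu$ normal, then $y\cdot u=yu$ when $yu\in B_d$, and $y\cdot u=0$ otherwise.
\item[\textup{(b)}] For each $v\in M_d^\xi$ there is $d'$ such that $\hgt(w\cdot v)\leq\max(d',\hgt w)$ for all normal $\xi$-words $w$.
\item[\textup{(c)}] If $v$ has type $d$ in a $\xi$-model $P$, then the linear map $M_d^\xi\to P$ given by $u\mapsto uv$ commutes with the letters.
\end{itemize}
\end{prop}

Before the proof, we explain how the proposition at stage $\xi$ lets the recursion continue. By (a), $f\cdot\eps=f|_d$ in $M_d^\xi$. By (c), the truncations $M_{d+1}^\xi\to M_d^\xi$ commute with the letters. So we can define a product on $E_\xi$ by
\[
(fg)|_d:=f\cdot(g|_d).
\]
By (c) again, $(fg)v=f(gv)$ in every $\xi$-model. Hence $E_\xi$ is a ring, containing the earlier $E_\eta$ as subrings. It is the inverse limit of its quotients by the left ideals $U_d:=\{f\,:\,f|_d=0\}$. If $g|_d$ has type $d'$, then $U_{d'}g\subseteq U_d$. Thus $E_\xi$ is a complete ring.

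Declare $\xi<\lambda$ active if $a_\xi\in E_\xi$ and $c_\xi:=a_\xi^2-a_\xi\neq0$. In that case choose any $w_\xi$ in the support of $c_\xi$.

\begin{proof}[Proof of Proposition \ref{Prop:WordModels}]
Conditions (a) and (b) imply that $v$ has type $d'':=\max(d,d')$. Indeed, a normal word outside $B_{d''}$ has a suffix $x_nu$ with $n>\max(d'',\hgt u)+1$, and this $x_n$ kills $u\cdot v$. So types need no separate check.

At stage $0$, use (a) as the definition; then (b) and (c) are immediate. Nothing changes at an inactive stage. At a limit stage take unions, and only (b) needs comment. Let $v\in M_d^\eta$, and write a normal word as $w_1w_2$, where $w_2$ is its longest suffix that is an $\eta$-word. By \eqref{Eq:Glue} and (a), $w_1$ acts on $w_2\cdot v$ by concatenation and truncation. So the bound from stage $\eta$ still works.

Now let $\xi$ be active, and abbreviate $z:=z_\xi$, $a:=a_\xi$, $c:=c_\xi$, and $M:=M_d^{\xi+1}$. The \emph{degree} of a word is its number of letters $z$. Each word of $B_d^{\xi+1}$ is uniquely a $\xi$-word followed by a \emph{stem} $t$, which is empty or begins with $z$. By \eqref{Eq:Glue},
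\[
M=\bigoplus_tM^\xi_{\max(d,\hgt t)}\,t.
\]
This makes $M$ a $\xi$-model, satisfying (a) and (b) for $\xi$-words. The old letters preserve stems and degrees.

{\bf The action of $z$}: Call a basis word $u$ \emph{good} if $zu$ is normal. The remaining basis words are precisely the words $w_\xi zu$ with $u$ good; all of these lie in $B_d$ because $\hgt w_\xi=\hgt z$. For good $u$, the vector $\tilde u:=c\cdot(zu)$ is a nonzero multiple of $w_\xi zu$ plus a combination of good words with stem $zu$. Hence the good words $u$ and the vectors $\tilde u$ form a basis compatible with stems. By induction on degree, define
\[
z\cdot u:=zu,\qquad z\cdot\tilde u:=zu-a\cdot(zu)-z\cdot(a\cdot u)-u.
\]
Then (a) holds, and the operator $Q=zcz+az+za-z+1$ kills good words. By \eqref{Eq:Riccati}, $Q\tilde u=Qczu=-Q(a\cdot u)$. As $a\cdot u$ has smaller degree than $\tilde u$, induction gives $Q=0$.

{\bf (b)}: By induction on degree, $z\cdot\tilde u=zg_u+h_u$. Here $g_u$ is a combination of good words, and each stem occurring in $h_u$ is either $zu$ or has smaller degree. Given $v$, there is therefore a finite set $\mathscr S$ of stems which contains those occurring in $v$, and contains those occurring in $h_u$ whenever $zu\in\mathscr S$. Put $G:=\{v\}\cup\{h_u\,:\,zu\in\mathscr S\}$. Choose $d'$ so that (b) holds for $\xi$-words acting on $G$, and so that $d'$ bounds the heights of $\tilde u$ and $g_u$ for $zu\in\mathscr S$.

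We show that $\hgt(w\cdot g)\leq H:=\max(d',\hgt w)$ for all $g\in G$ and all normal $w$, by induction on the degree of $w$. Degree $0$ holds by the choice of $d'$. Otherwise write $w=w_1zw_2$ with $w_2$ a $\xi$-word. The vector $w_2\cdot g$ has height at most $H$, and its stems lie in $\mathscr S$. So $z\cdot(w_2\cdot g)$ is $zg'$ plus a combination of members of $G$, where $g'$ is a combination of good words of height at most $H$. By \eqref{Eq:Glue}, $w_1$ acts on $zg'$ by concatenation and truncation. The inductive hypothesis handles its action on $G$.

{\bf (c)}: For each stem $t$, the vector $tv$ has type $\max(d,\hgt t)$ in $P$ viewed as a $\xi$-model. So the map commutes with the old letters, by (c) at stage $\xi$. It commutes with $z$ on good words by definition. It does so on the vectors $\tilde u$ by induction on degree, since $Q=0$ on both spaces.
\end{proof}

\begin{thm}\label{Thm:Countable}
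For every field $k$, there is a countably generated module over a $k$-algebra that has finite exchange but not countable exchange.
\end{thm}
\begin{proof}
By Lemma \ref{Lemma:Realize}, $E:=E_\lambda$ is the endomorphism ring of a countably generated module over a $k$-algebra. Each $a\in E$ has countable support, so $a=a_\xi\in E_\xi$ for some $\xi<\lambda$. Either $a$ is idempotent, or $z_\xi$ solves $Q=0$. Hence the module has finite exchange.

The family $(x_n)$ is null; let $s$ be its sum. Suppose that countable exchange holds. Applying \eqref{Eq:Criterion} to $(1-s,x_0,x_1,\ldots)$ gives orthogonal idempotents $g=r(1-s)$ and $e_n=r_nx_n$ with sum $1$. Thus
\[
1=r+\sum_n(r_n-r)x_n.
\]
Right multiplication by $x_n$ is concatenation, so comparing coefficients yields
\[
g(\eps)=r(\eps)=1,\qquad r_n(w)=r(w)-r(wx_n).
\]
All powers of $x_n$ lie in $B_n$, and $r|_n$ has finite support. Hence $r_n(x_n^j)\neq0$ for some $j\geq0$. In particular, $r_n|_n\neq0$ for every $n$.

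Let $h$ be the height of the nonzero vector $g|_0$, and put $n:=h+1$. In $M_0^\lambda$ we have
\[
x_n\cdot(g|_0)=\sum_{u\in B_0,\ \hgt u=h}g(u)\,x_nu\neq0.
\]
For $u$ in this sum and $w$ normal, the word $wx_nu$ is normal. Indeed, a forbidden factor containing the displayed $x_n$ would end in a letter of $u$ of height at least $n$. Moreover, $wx_nu\in B_0$ exactly when $w\in B_n$. Therefore
\[
(e_ng)|_0=\sum_{w\in B_n}\ \sum_{u\in B_0,\ \hgt u=h}r_n(w)g(u)\,wx_nu.
\]
These words are distinct, since $x_n$ does not occur in $u$. So $e_ng\neq0$, contradicting orthogonality.
\end{proof}

The number of generators is optimal. For a finitely generated module, every summable family has only finitely many nonzero members, and so finite exchange implies full exchange.

\section{Exchange problems and cells}\label{Section:Cells}

To treat larger cardinals we must adjoin solutions for infinite families. This section prepares one such step. Throughout, $\Lambda$ is a complete $k$-algebra.

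A \emph{problem} in $\Lambda$ is a null family $(a_i)_{i\in I}$ whose sum $e$ is idempotent and satisfies $a_ie=a_i$ for all $i$. For a discrete module $M$, let $\pi_i$ be the coordinate projections of the direct sum $M^{(I)}$, and define
\[
A\colon M\to M^{(I)},\quad m\mapsto(a_im)_i,\qquad\quad\sigma\colon M^{(I)}\to eM,\quad(y_i)_i\mapsto e\sum_iy_i.
\]
Then $\sigma A=e$ and $Ae=A$. So $M^{(I)}=AM\oplus KM$, where $KM:=\ker\sigma$, and the projection onto $KM$ is $1-A\sigma$. The same formula defines $\sigma b$ for a null family $b\in\Lambda^I$. For such $b$ we write $bm:=(b_im)_i\in M^{(I)}$.

A \emph{solution} on $M$ is a family of $k$-linear operators $z_i$ satisfying
\begin{equation}\label{Eq:Solution}
z_i=ez_i,\qquad\sum_iz_ia_i=e,\qquad z_ia_iz_j=\delta_{ij}z_j.
\end{equation}
The $z_ia_i$ are then orthogonal idempotents with sum $e$. Put $\rho(y):=\sum_iz_iy_i$. The equations say that $\rho$ maps into $eM$, that $\rho A=e$, and that $\rho\pi_iA\rho=\rho\pi_i$. Given the first two conditions, the third says that $\ker\rho$ is \emph{graded}, meaning stable under all $\pi_i$. Thus solutions correspond to graded vector space complements of $AM$ in $M^{(I)}$.

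For a nonempty finite set $S\subseteq I$, put $M_S:=\{m\in eM\,:\,a_jm=0\text{ for }j\notin S\}$, so that $AM_S=AM\cap M^{(S)}$. Consider the $t\in k^S$ such that $\sum_it_i\pi_i$ preserves $AM_S$ for every discrete $M$. They form a unital subalgebra of $k^S$, and so they are the functions constant on the parts of some partition of $S$. Call $S$ \emph{connected} if there is only one part. Call the problem \emph{connected} if every finite subset of $I$ lies in a finite connected set.

\begin{lemma}\label{Lemma:Components}
If $(a_i)_{i\in I}$ is null with sum $1$, then $I$ has a partition into sets $D$ such that each $(a_i)_{i\in D}$ is a connected problem. The sums $e_D$ of these problems are orthogonal idempotents with sum $1$.
\end{lemma}
\begin{proof}
If $S\subseteq S'$, then each part of $S$ lies in a part of $S'$. Each part $C$ of $S$ is connected, since a function that preserves every $AM_C$, extended by zero, preserves every $AM_S$. Declare two indices equivalent if they lie in one part of some finite set. This is an equivalence relation, and each finite subset of a class $D$ lies in a finite connected subset of $D$.

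Every $m\in M$ lies in some $M_S$, and $D\cap S$ is a union of parts of $S$. Hence $\sum_{i\in D}\pi_iAm\in AM$. Applying $\sigma$ shows that this vector is $Ae_Dm$. So $a_ie_D$ is $a_i$ for $i\in D$ and is $0$ otherwise, which gives the claims about the $e_D$. For finite $S\subseteq D$, the spaces $M_S$ are the same for the subfamily as for the whole family. Hence the subfamily is connected.
\end{proof}

Now fix a connected problem, with a distinguished index $0\in I$. For $i\in I$, let $c_i$ be the null family $(\delta_{ij}a_i-a_ja_i)_{j\in I}$. Thus $\sigma c_i=0$ and
\[
c_im=(1-A\sigma)\pi_iAm.
\]
For arbitrary scalars $t_i$, the sum $\sum_it_ic_i$ is again a null family.

\begin{lemma}\label{Lemma:Cells}
There are linear functionals $\varphi_i$, for $i\in I\setminus\{0\}$, on the null families in $\Lambda^I$, such that $\varphi_i(\sum_{j\neq0}t_jc_j)=t_i$ and the following holds. Given an open left ideal $U$ and a finite set $S_0\subseteq I$, there are a discrete module $C=\Lambda v$ with $ev=v$, a finite set $S\supseteq S_0\cup\{0\}$, and a subspace $Y\subseteq KC$, such that
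\begin{itemize}
\item[\textup{(1)}] $a_jv=0$ for $j\notin S$, and every $r\in\Lambda e$ with $rv=0$ lies in $U$,
\item[\textup{(2)}] the vectors $c_iv$, for $i\in S\setminus\{0\}$, form a basis of a complement of $Y$ in $KC$, and
\item[\textup{(3)}] $bv\in Y$ for every null family $b$ killed by $\sigma$ and by all the $\varphi_i$.
\end{itemize}
\end{lemma}
\begin{proof}
Well-order the finite connected sets containing $0$. For $i\neq0$, let $S(i)$ be the first one containing $i$. By connectedness, each nontrivial linear combination of the $c_j$, $j\in S(i)\setminus\{0\}$, is nonzero on some vector in some $M_{S(i)}$. Taking a finite direct sum, we find a discrete module $P_i$ and $p_i\in(P_i)_{S(i)}$ for which these $c_jp_i$ are linearly independent. Since $c_jp_i=0$ for $j\notin S(i)$, there is a functional $\psi_i$ on $P_i^{(I)}$ with $\psi_i(c_jp_i)=\delta_{ij}$ for all $j\neq0$. Put $\varphi_i(b):=\psi_i(bp_i)$.

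If $0\neq j\in S(i)$, then $S(j)$ comes no later than $S(i)$. By induction along the well-ordering, every finite subset of $I$ lies in a finite set $S$ that contains $S(j)$ whenever $0\neq j\in S$. Choose such an $S$ containing $S_0$, $0$, and all $j$ with $a_j\notin U$. Put
\[
v:=\bigl(e+U,(p_i)_{i\in S\setminus\{0\}}\bigr)\in\Lambda/U\oplus\bigoplus_{i\in S\setminus\{0\}}P_i.
\]
Let $Y$ be the common kernel in $KC$ of the functionals induced by the $\psi_i$, $i\in S\setminus\{0\}$. All three conditions follow.
\end{proof}

We call $(C,v,S,Y)$ a \emph{cell}. Starting from a discrete module $M_0$, put $Y_0:=KM_0$. Given $Y_d\subseteq KM_d$, choose a basis $\mathscr B_d$ of $Y_d$. For each $n\in\mathscr B_d$ choose a cell $(C_n,[n],S_n,Y_n')$ such that $S_n$ contains the support of $n\in M_d^{(I)}$. Put
\begin{equation}\label{Eq:CellExtension}
M_{d+1}:=\bigoplus_{n\in\mathscr B_d}C_n,\qquad Y_{d+1}:=\bigoplus_{n\in\mathscr B_d}Y_n',\qquad M':=\bigoplus_{d\geq0}M_d,\qquad\mathscr B:=\bigcup_{d\geq0}\mathscr B_d.
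\end{equation}
Extend $n\mapsto[n]$ linearly to each $Y_d$. Taking $X=0$ in the next lemma gives a solution on $M'$ with $\rho(n)=[n]$.

\begin{lemma}\label{Lemma:Solve}
Let $0\to X\to P\to M'\to0$ be an exact sequence of discrete modules, with a $k$-linear section $\iota$. Suppose that $X$ carries a solution. For each $n\in\mathscr B$, let $\langle n\rangle\in eP$ be a lift of $[n]$ killed by all $a_j$ with $j\notin S_n$. Then the solution on $X$ extends to a solution on $P$ with $\rho(\iota n)=\langle n\rangle$ for $n\in\mathscr B$. It induces on $M'$ the solution obtained when $X=0$.
\end{lemma}
\begin{proof}
For $n\in\mathscr B$ and $i\in S_n$, put $v_{n,i}:=\pi_i(\iota n-A\langle n\rangle)$. Then $\sum_{i\in S_n}v_{n,i}=\iota n-A\langle n\rangle$. Map these vectors to $M'^{(I)}/AM'\cong KM'=\bigoplus_dKM_d$. For $n\in\mathscr B_d$, their sum maps to $n$, while $v_{n,i}$ maps to $-c_i[n]$ plus an element of $KM_d$. By Lemma \ref{Lemma:Cells}(2), the vectors $n\in\mathscr B$ and $c_i[n]$, $i\in S_n\setminus\{0\}$, form a basis of $KM'$. By triangularity, the images of the $v_{n,i}$ also form a basis.

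The functor $M\mapsto M^{(I)}/AM\cong KM$ is exact, being a direct summand of $M\mapsto M^{(I)}$. So the $v_{n,i}$, together with the graded complement of $AX$ in $X^{(I)}$, span a graded complement of $AP$. The corresponding solution has all the stated properties.
\end{proof}

\section{Separating the exchange properties}\label{Section:Hierarchy}

Fix an infinite cardinal $\kappa$, and put $\lambda:=|k|^\kappa$. Then $\lambda^\kappa=\lambda$, and $\lambda$ has cofinality greater than $\kappa$. Take one block $\{x_\alpha\,:\,\alpha<\kappa\}$, and singleton blocks $\{z_{\xi,i}\}$ for $\xi<\lambda$ and $i<\kappa$. Form $F$ as in Definition \ref{Def:F}. Let $F_\xi$ consist of the series involving only the $x_\alpha$ and the $z_{\eta,i}$ with $\eta<\xi$.

Supports have size at most $\kappa$. So $|F|=\lambda$, and any family of fewer than $\kappa$ series lies in some $F_\xi$ with $\xi<\lambda$. List in a sequence of length $\lambda$ all families in $F$ indexed by nonzero cardinals below $\kappa$, with each occurring cofinally often.

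At each stage $\xi$ we will impose relations on the letters $z_{\xi,i}$. In this section, a \emph{$\xi$-model} is a discrete $F_\xi$-module satisfying the relations imposed before stage $\xi$. Let $E_\xi$ be $F_\xi$ modulo the annihilator of all $\xi$-models, with the annihilators of their elements as a base of neighborhoods of $0$. We will also define an increasing chain of closed subspaces $N_\xi\subseteq F_\xi$ of \emph{normal} series.

\begin{prop}\label{Prop:Main}
The following hold for every $\xi\leq\lambda$.
\begin{itemize}
\item[\textup{(A)}] If $m$ is an element of a $\xi$-model, then $N_\xi m=F_\xi m$.
\item[\textup{(B)}] For every tree $T$ there are a $\xi$-model $M$, an element $m\in M$, and a linear map $\tau\colon M\to F$ with $\tau(fm)=f|_T$ for all $f\in N_\xi$.
\item[\textup{(C)}] For every word $u$ there is a set $\mathscr V$ of fewer than $\kappa$ open left ideals of $E_\xi$ with the following property. Given $\alpha<\kappa$ and an element $x$ of a $\xi$-model $X$, the map $E_\xi\to X$ defined on normal representatives by $f\mapsto(f/x_\alpha u)x$ restricts to a module homomorphism on some $V\in\mathscr V$.
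\end{itemize}
\end{prop}

Again we first explain the recursion. By (B), the continuous map $N_\xi\to E_\xi$ is a topological embedding. By (A) its image is dense. Since $N_\xi$ is complete and $E_\xi$ is Hausdorff, the map is bijective. So every element has a unique normal representative, and $E_\xi$ is a complete algebra whose discrete modules are the $\xi$-models. We identify $E_\xi$ with $N_\xi$.

Put $N_0:=F_0$. At a limit stage, let $N_\xi$ be the closure of the union of the earlier spaces. Call $\xi<\lambda$ \emph{active} if the $\xi$th family $(a_i)_{i\in I}$ lies in $N_\xi$ and is a connected problem in $E_\xi$. If $\xi$ is not active, impose $z_{\xi,i}=0$ for all $i$, and put $N_{\xi+1}:=N_\xi$.

If $\xi$ is active, impose \eqref{Eq:Solution} on the letters $z_i:=z_{\xi,i}$ with $i\in I$, and set the other $z_{\xi,i}$ to zero. Fix the functionals $\varphi_i$ of Lemma \ref{Lemma:Cells}. For a null family $b\in N_\xi^I$, put $\hat b:=\sum_iz_ib_i\in F$. A \emph{normal product} of degree $0$ is an element of $N_\xi$. A normal product of degree $d\geq1$ is a product
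\[
r\,\hat b^1\cdots\hat b^d,
\]
computed in $F$ from normal representatives, where
\begin{itemize}
\item $r\in E_\xi e$,
\item $\sigma b^p=0$ in $E_\xi$ for all $p$, and
\item for $p<d$, the family $b^p$ has entries in $E_\xi e$ and is killed by all the $\varphi_i$.
\end{itemize}
Let $N_{\xi+1}$ be the closed span of the normal products. By induction, every $N_\xi$ is stable under left concatenation by each $x_\alpha$.

\begin{proof}[Proof of Proposition \ref{Prop:Main}]
We prove the statements at stage $\theta$, assuming them at all earlier stages.

{\bf (A)}: This is clear at stage $0$ and after an inactive stage. It passes to limits because $F_\theta m$ is spanned by the vectors $wm$, with $w$ a word. So let $\theta=\xi+1$ with $\xi$ active. Let $L_d$ be the span of the vectors $fm$, with $f$ a normal product of degree at most $d$. It is an $E_\xi$-module. It suffices to prove $\rho(L_d^{(I)})\subseteq L_{d+1}$, which we do by induction on $d$.

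The space $L_d^{(I)}$ is spanned by vectors $bv$, with $b$ finitely supported. Here either $v=m$, or else $v=\hat b^1\cdots\hat b^{d'}m$ comes from a normal product with $1\leq d'\leq d$ and $b$ has entries in $E_\xi e$. Put $b':=b-A\sigma b$. Since $\rho(A\sigma bv)=(\sigma b)v\in L_d$, we need only consider $\rho(b'v)$. If $v=m$, this is $e\hat b'm\in L_1$. Otherwise put $b'':=b'-\sum_{i\neq0}\varphi_i(b')c_i$, so that $\rho(b''v)=e\hat b''v\in L_{d+1}$. What remains is a finite combination of the vectors $\rho(c_iv)$. We have $v=\rho(n)$ for some $n\in L_{d-1}^{(I)}$, and so by induction
\[
\rho(c_iv)=\rho\pi_iA\rho(n)-ea_iv=\rho(\pi_in)-ea_iv\in L_d.
\]

{\bf (B)}: We make the construction depend on some choices that are needed for (C). Fix a tree $T$ and a word $u\in T$; for (B) alone one can take $u=\eps$. Say that $u$ \emph{splits} at an active stage $\xi<\theta$, with index set $I$, if
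\[
u=u'z_{\xi,j}u''\qquad\text{with $j\in I$ and $u'\in F_\xi$.}
\]
This factorization is unique, and $u$ splits at only finitely many stages. A \emph{parameter} assigns to each such $\xi$ a finite set $S_\xi\subseteq I$, and a member $V_\xi$ of the set given by (C) for $u'$ at stage $\xi$. There are fewer than $\kappa$ parameters. Fix one.

We build a chain of $\xi$-models $M^\xi$, $\xi\leq\theta$, containing an element $m$, with compatible linear maps $\tau$ such that
\begin{equation}\label{Eq:Tau}
\tau(fm)=f|_T\qquad\text{for }f\in N_\xi.
\end{equation}
Both sides are linear and locally constant in $f$, so the equation passes to closed spans. Let $M^0:=F_0/(F_0\cap U_T)$, with the words of $T$ that lie in $F_0$ as a basis. Let $m:=\eps$, and let $\tau$ be the inclusion. Take unions at limits, and let the new letters act as zero at inactive stages.

At an active stage $\xi$, let $M^{\xi+1}$ be the module $M'$ of \eqref{Eq:CellExtension} built on $M_0:=M^\xi$, with the following choice of cells. Suppose that $\tau$ is defined on $M_d$. For $n\in Y_d$, put $\check n:=\sum_iz_i\tau(n_i)$. For $n\in\mathscr B_d$, apply Lemma \ref{Lemma:Cells} with $U$ so small that $(r\check n)|_T=0$ for all $r\in U$. If $u$ splits at $\xi$, also require $U\subseteq V_\xi$ and $S_n\supseteq S_\xi$. Then
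\[
\tau(r[n]):=(r\check n)|_T\qquad(r\in E_\xi e)
\]
is well defined on $C_n$. By linearity this formula holds for all $n\in Y_d$.

Let $f=r\hat b^1\cdots\hat b^d$ be a normal product with $d\geq1$. Write $f=r\sum_iz_ig_i$, where the $g_i:=b_i^1\hat b^2\cdots\hat b^d$ form a null family of normal products of degree $d-1$. Induction on $d$ shows that
\begin{equation}\label{Eq:Evaluate}
n:=(g_im)_i\in Y_{d-1},\qquad\hat b^1\cdots\hat b^dm=[n].
\end{equation}
Indeed, for $d=1$ the membership follows from $\sigma b^1=0$, and for $d>1$ it follows from Lemma \ref{Lemma:Cells}(3). Since $T$ is closed under suffixes, another induction on $d$ gives
\[
\tau(fm)=\Bigl(r\sum_iz_i(g_i|_T)\Bigr)\Big|_T=f|_T.
\]
This proves \eqref{Eq:Tau} at stage $\xi+1$, and hence (B).

{\bf (C)}: Let $T$ be the tree of suffixes of $u$. Let $\mathscr V$ consist of the annihilators of $m\in M^\theta$, one for each parameter. Fix $\alpha$, a $\theta$-model $X$, and $x\in X$. Write $\partial f:=f/x_\alpha u$. At a stage where $u$ splits, write $\partial'f:=f/x_\alpha u'$. Choose the parameter so that, at each such stage $\xi$,
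\begin{itemize}
\item $f\mapsto(\partial'f)x$ is a homomorphism on $V_\xi$, and
\item $(\partial'a_i)x=0$ for $i\notin S_\xi$.
\end{itemize}
The second condition can be met because $(a_i)$ is null and $X$ is discrete.

We build a chain of exact sequences $0\to X\to P^\xi\to M^\xi\to0$ of $\xi$-models, with compatible linear sections $\iota$, such that
\begin{equation}\label{Eq:Twist}
f\iota(m)=\iota(fm)+(\partial f)x\qquad\text{for }f\in N_\xi.
\end{equation}
This suffices, since at $\xi=\theta$ it gives $(\partial f)x=f\iota(m)$ for all $f$ in the annihilator of $m$.

Let $P^0:=M^0\oplus X$ as a vector space. The letters act diagonally, except that if $u\in F_0$, then $x_\alpha\iota(u)$ has the extra summand $x$. Equation \eqref{Eq:Twist} holds for words by induction on length. It also passes to closed spans, so only the active stages need attention.

Let $\xi$ be active. If $u$ splits at $\xi$, let $t(n)$ be the coefficient of $z_ju''$ in $\check n$. Otherwise put $t(n):=0$ and $\partial':=0$. For $n\in\mathscr B$, define
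\[
P_n:=(E_\xi e\oplus X)\big/\{(h,-t(n)(\partial'h)x)\,:\,h\in E_\xi e,\ h[n]=0\}.
\]
The denominator is a submodule by the choice of $V_\xi$, and it is open. So $P_n$ is a discrete extension of $C_n$ by $X$. Let $\langle n\rangle$ be the class of $(e,0)$. For $r\in E_\xi e$, let $\iota(r[n])$ be the class of $(r,-t(n)(\partial'r)x)$. Then
\begin{equation}\label{Eq:CellTwist}
r\langle n\rangle=\iota(r[n])+t(n)(\partial'r)x.
\end{equation}
In particular, $a_i\langle n\rangle=0$ for $i\notin S_n$. Let $P^{\xi+1}$ be the sum of $P^\xi$ and all the $P_n$, amalgamated over $X$. Lemma \ref{Lemma:Solve} makes it a $(\xi+1)$-model extending $M^{\xi+1}$ by $X$. Extend $n\mapsto\langle n\rangle$ linearly, so that \eqref{Eq:CellTwist} holds on each $Y_d$.

Take a normal product $f=r\sum_iz_ig_i$ and $n$ as in \eqref{Eq:Evaluate}. By induction on degree, \eqref{Eq:Twist} holds for the $g_i$. Hence
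\[
f\iota(m)=r\Bigl(\langle n\rangle+\sum_iz_i(\partial g_i)x\Bigr)=\iota(fm)+\Bigl(t(n)\partial'r+r\sum_iz_i\partial g_i\Bigr)x.
\]
The last bracket equals $\partial f$ in $F$. To see this, consider a word of $f$ ending in $x_\alpha u$. If the displayed $x_\alpha$ comes from some $g_i$, the word contributes to the second term. If it comes from $r$, then $u$ splits at $\xi$, and the total contribution of such words is $g_j(u'')\partial'r$. Finally, $g_j(u'')=t(n)$ by \eqref{Eq:Tau}. This proves \eqref{Eq:Twist} at stage $\xi+1$.
\end{proof}

\begin{thm}\label{Thm:Hierarchy}
For every field $k$ and every infinite cardinal $\kappa$, there is a module over a $k$-algebra that has $\mu$-exchange for all $\mu<\kappa$, but does not have $\kappa$-exchange.
\end{thm}
\begin{proof}
Realize $E:=E_\lambda$ as an endomorphism ring by Lemma \ref{Lemma:Realize}. Uniqueness of normal representatives shows that the $E_\xi$ are topological subrings of $E$. Their union is $E$, because $F=\bigcup_{\xi<\lambda}F_\xi$.

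Consider a connected problem in $E$ indexed by a nonzero cardinal below $\kappa$. For some $\xi$, it is the $\xi$th family and lies in $N_\xi$. It is connected in $E_\xi$, since discrete $E$-modules are discrete $E_\xi$-modules. So $\xi$ is active. The elements $z_{\xi,i}a_i\in Ea_i\cap eEe$ are then orthogonal idempotents with sum $e$. Together with Lemma \ref{Lemma:Components}, this proves \eqref{Eq:Criterion} for every $\mu<\kappa$.

Next, any action of the $x_\alpha$ on $k$ with finitely many nonzero values extends to a one-dimensional $\lambda$-model. At an active stage where $e$ acts as $0$, let all $z_i$ act as $0$. Where $e$ acts as $1$, choose $i$ with $a_i$ acting nontrivially, let $z_i$ act as its inverse, and let the other $z_j$ act as $0$. Let $X_\alpha$ be such a model in which $x_\alpha$ acts as $1$ and the other $x_\beta$ act as $0$.

Put $s:=\sum_\alpha x_\alpha$, and suppose that $\kappa$-exchange holds. Then there are orthogonal idempotents $g\in E(1-s)$ and $e_\alpha=r_\alpha x_\alpha$ with sum $1$. A model in which every $x_\alpha$ acts as $0$ shows that $g\neq0$. On $X_\alpha$, all these idempotents except $e_\alpha$ vanish, and so $r_\alpha$ acts as $1$.

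Choose a word $u$ in the support of the normal representative of $g$ that is not a proper suffix of another such word. Let $\mathscr V$ be given by (C) for $u$. The family $(x_\alpha g)_\alpha$ is null and $|\mathscr V|<\kappa$, so some $x_\alpha g$ lies in every member of $\mathscr V$. Its normal representative is the concatenation $x_\alpha g$, and $(x_\alpha g)/x_\alpha u$ is the nonzero scalar $g(u)$.

Apply (C) to this $\alpha$ and to $1\in X_\alpha$. We obtain a homomorphism from a left ideal containing $x_\alpha g$ into $X_\alpha$, which sends $x_\alpha g$ to $g(u)$. It sends $e_\alpha g=r_\alpha x_\alpha g$ to $r_\alpha g(u)=g(u)\neq0$. This contradicts $e_\alpha g=0$.
\end{proof}

Our constructions leave open whether the Jacobson radical of a reorderable $I_0$-ring is closed under uncountable sums \cite[Question 11.8]{Nielsen}. They also give no control over the base ring. We end with two questions.

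\begin{question}
Does finite exchange imply full exchange for abelian groups?
\end{question}

\begin{question}
For uncountable $\kappa$, can the module in Theorem \ref{Thm:Hierarchy} be generated by $\kappa$ elements?
\end{question}

\begin{thebibliography}{99}

\bibitem{Bergman} G.~M. Bergman, \emph{The diamond lemma for ring theory}, Adv. Math. \textbf{29} (1978), 178--218.

\bibitem{CJ} P.~Crawley and B.~J\'onsson, \emph{Refinements for infinite direct decompositions of algebraic systems}, Pacific J. Math. \textbf{14} (1964), 797--855.

\bibitem{KLN} D.~Khurana, T.~Y. Lam, and P.~P. Nielsen, \emph{Exchange elements in rings, and the equation $XA-BX=I$}, Trans. Amer. Math. Soc. \textbf{369} (2017), 495--516.

\bibitem{Nicholson} W.~K. Nicholson, \emph{Lifting idempotents and exchange rings}, Trans. Amer. Math. Soc. \textbf{229} (1977), 269--278.

\bibitem{NielsenAbelian} P.~P. Nielsen, \emph{Abelian exchange modules}, Comm. Algebra \textbf{33} (2005), 1107--1118.

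\bibitem{NielsenCountable} P.~P. Nielsen, \emph{Countable exchange and full exchange rings}, arXiv:math/0406230.

\bibitem{Nielsen} P.~P. Nielsen, \emph{Algebraization of infinite summation}, arXiv:2508.14290.

\bibitem{OR} K.~Oshiro and S.~T. Rizvi, \emph{The exchange property of quasi-continuous modules with the finite exchange property}, Osaka J. Math. \textbf{33} (1996), 217--234.

\bibitem{PS} L.~Positselski and J.~\v{S}\v{t}ov\'{\i}\v{c}ek, \emph{Topologically semisimple and topologically perfect topological rings}, arXiv:1909.12203.

\bibitem{Warfield} R.~B. Warfield, Jr., \emph{Exchange rings and decompositions of modules}, Math. Ann. \textbf{199} (1972), 31--36.

\bibitem{ZZ} B.~Zimmermann-Huisgen and W.~Zimmermann, \emph{Classes of modules with the exchange property}, J. Algebra \textbf{88} (1984), 416--434.

\end{thebibliography}

\end{document}
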